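\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\renewcommand{\thesection}{\Roman{section}}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\sP}{\mathsf P}

\begin{document}

\title{The Yang-Lee Edge of Ising-Kac Models\\ below Six Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper derives the imaginary cubic field theory from the Ising ferromagnet near its
\emph{Yang-Lee edge}, for Kac interactions in dimensions two to five. We bound the correlations
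in imaginary field by means of a determinantal representation, and insert these bounds into a
truncated flow equation. We prove that, as the range tends to infinity, the rescaled spin
correlations and the rescaled distribution of the Lee-Yang zeros converge. The limit is non-Gaussian and
\emph{depends neither on the temperature nor on the Kac potential}.
\end{abstract}

\section{Introduction}

The Lee-Yang theorem \cite{LY} confines the zeros of the partition function of an Ising
ferromagnet to purely imaginary values $i\theta$ of the magnetic field. At high temperature the
zeros leave a gap $|\theta|<\theta_c$, whose end point is the Yang-Lee edge. After the numerical
work \cite{KG}, Fisher \cite{Fi} predicted that this edge is a critical point, governed by the action
\begin{equation}\label{fisher}
\int_{\mathbb R^d}\Big[\frac12(\partial\phi)^2+\frac12\phi^2+\frac{ig}{6}\phi^3+iz\phi\Big].
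\end{equation}
The prediction, reviewed in \cite{Ca2}, has three parts.

\begin{itemize}
\item Near the edge the spins should fluctuate like the field \eqref{fisher}. Below six dimensions their
correlations should thus become Euclidean invariant and remain \emph{non-Gaussian}.

\item The distribution of the zeros near the edge should be \emph{universal}. The temperature and the shape of
the interaction should only fix an origin and a system of units.

\item At the edge itself there should be power laws whose exponents depend only on $d$. For $d=2$ their
values were predicted in \cite{Ca1}.
\end{itemize}

Rigorous results are much more limited. The zeros of the Curie-Weiss model are understood globally
\cite{Ka} and locally \cite{LHW}, but that model has no spatial structure. On $\mathbb Z^d$ the first zero
is monotone in the couplings \cite{CJN}, and its thermodynamic limit is a singularity of the free
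energy \cite{JN}. Correlations are analytic away from the imaginary axis \cite{FR}. For repulsive gases at
negative activity, which should belong to the same class, there is an exact relation with branched
polymers \cite{BI}. None of these results connects an Ising model with \eqref{fisher}.

For the ordinary critical point such a connection is known in the Kac limit, in which the range $R$ of the
interaction tends to infinity inside a shrinking critical window. One obtains the $\phi^4$ theory in two
dimensions \cite{CMP,MW,HI} and its stochastic dynamics in three dimensions \cite{GMW}. These works rely
on the positivity of the Gibbs weight, which is lost in imaginary field.

In this paper we prove the first two parts of Fisher's prediction in the Kac limit, for $2\le d\le5$ and at every
temperature above the mean field critical one. Our main result, Theorem \ref{main}, concerns distances of order
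$R^{6/(6-d)}$ and a window of fields of width $R^{-4d/(6-d)}$. In that regime the infinite volume cumulants of the spins converge,
without extraction of subsequences, in a whole cut plane of fields. Their limits are universal and Euclidean
invariant. At the reference point of the window they solve the renormalized Dyson-Schwinger equations of \eqref{fisher} and admit its Feynman series as
asymptotic expansion. The distribution of the zeros converges to a universal non-zero measure, and this locates the edge up to
the width of the window. We do not address the third part of the prediction.

The main difficulty is the large field problem for a complex weight, in dimensions as high as five. We avoid it by
working only with moments. Along any two non-negative directions the partition function is a limit of
\emph{determinants}, so that all cumulants are bounded linearly by the two-point function, see Lemma \ref{det}.
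This extends to imaginary fields the type of inequality found by Newman \cite{Ne}. The same determinants were used to
control logarithmic derivatives in \cite{MSS}. We then bound the two-point function by a continuity argument, as
Brydges, Fr\"ohlich and Sokal did for $\phi^4_3$ \cite{BFS}. Their skeleton inequalities are replaced by
Polchinski's equation \cite{Po,KKS}, solved to a finite order. The idea of truncating a flow equation and estimating its
remainder separately comes from \cite{Du,DFG,DGR}.

Section II introduces the model and its counterterms. Section III derives the flow identities and states the
theorem, which is proved in Section IV. Appendix A treats the elimination of the spins, and Appendix B
compares the limit with perturbation theory.

\section{Effective action}

Throughout the paper $d\in\{2,3,4,5\}$ and $\kappa:=(6-d)/2$. A \emph{Kac potential} is an even function
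$0\le j\in C_c^\infty(\mathbb R^d)$ with $\int j=1$ and $\int x_kx_l\,j=2\delta_{kl}$. We do not assume
$\hat j\ge0$. We fix a compact interval $I\subset(0,1)$ and a convex $O(d)$-invariant set $\mathcal J$ of Kac
potentials, compact in $C_c^\infty$. Any two potentials lie in such a set. For $\beta\in I$ and
$j\in\mathcal J$, the partition function of the spins $\sigma_k=\pm1$, $k\in(\mathbb Z/M\mathbb Z)^d$, is
\begin{equation}\label{Z}
Z:=\sum_\sigma\exp\Big\{\frac{\beta}{2R^d}\sum_{k,l}j\Big(\frac{k-l}{R}\Big)\sigma_k\sigma_l+i\theta\sum_k\sigma_k\Big\}.
\end{equation}
When $Z\ne0$ we write $\la\cdot\ra$ for the normalized expectation. Semicolons denote cumulants.

We choose a number $g>0$, which only fixes the unit of length, and define $\ep,a,L,\zeta$ by
\begin{equation}\label{units}
g\ep^\kappa=2\sqrt{1-\beta}\,R^{-d/2},\quad a=\frac\ep R,\quad L=aM,\quad
\zeta=\frac{\sqrt{\beta a^d}}{\ep}=c_\beta g\ep^2,
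\end{equation}
where $c_\beta:=\frac12\sqrt{\beta/(1-\beta)}$. The site $k$ is placed at the point $ak$ of a continuous torus of
side $L$. The interaction is then $\beta a^dJ$, with $J(x):=\ep^{-d}j(x/\ep)$. We also allow the lattice and the torus to
be rotated, $J$ being kept fixed. Kernels are periodized and identified with convolution operators, and $|x|$ is the
distance to $0$ on the torus. The rescaled magnetic field $z$ and the rescaled spin field $\Phi$ are given by
\begin{gather}
\theta=\theta_R-\zeta\ep^2z,\qquad \theta_R:=u-\beta\tan u-\zeta\ep^2\nu,\label{theta}\\
\Phi(f):=\zeta\ep^2\sum_xf(x)\big(\sigma_x-\la\sigma_x\ra\big).
\end{gather}
The real counterterms $u$ and $\nu$ are chosen in Section \ref{counter}.

Until Section \ref{complex}, $z$ is real and $|z|\le1$. We assume that $R$ is large, $g$ is small,
$\ep\le\sqrt{1-\beta}$ and $L\ge2$. The letter $K$ denotes constants which are uniform in all these parameters, and in
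$\beta\in I$, $j\in\mathcal J$. We write $\partial$ for spatial derivatives, $\nabla$ for the functional gradient,
$\nabla_f:=f\cdot\nabla$ and $\Delta_B:=\nabla\cdot B\nabla$.

A \emph{path} is a variation of $\log\ep$, $\beta$, $j$ and of the orientation of the lattice, at constant bounded speed in
a parameter $\alpha\in[0,1]$. Along a path $g$ and $M$ are fixed, $z=0$, and $\ep$ is small and changes at most by a factor 2.
A prime is the $\alpha$-derivative at fixed positions or momenta. A dot, or $\partial_\alpha$, is the derivative in
coordinates which move with the lattice. The sites have velocity $\Omega x$, with $\Omega$ a bounded matrix.

We introduce
\begin{equation}
A:=\ep^{-2}\big(1-(1-\ep^2)J\big),\qquad C:=JA^{-1}.
\end{equation}
A Gaussian field whose covariance has negative Fourier modes is, by convention, purely imaginary in those modes.
Let $\xi$ be a centered Gaussian field of covariance $\ep^2J$, independent of the spins. The
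Hubbard-Stratonovich field, defined on the whole torus, is
\begin{equation}\label{phi}
\phi(x):=\zeta^{-1}\Big(\beta a^d\sum_yJ(x-y)\sigma_y+i\theta-iu\Big)+\xi(x).
\end{equation}
Thus $\phi(f)=\Phi(Jf)+\xi(f)+\la\phi(f)\ra$. We set
\[
\Psi:=\exp\Big\{\sum_y\sigma_y\big(iu+\zeta\phi(y)\big)-\int\Big[\frac{1-\ep^2}{2\ep^2}\phi^2-\frac{i(\theta-u)}{\zeta\ep^2}\phi\Big]\Big\},
\qquad F:=-\nabla\log\Psi .
\]

\begin{lemma}
For polynomials $H$ in $\phi$,
\begin{gather}
\la\phi(f)H\ra=\la\nabla_{Cf}H\ra-\la F(Cf)H\ra,\label{DS0}\\
\big\la\big[\sigma_y\cosh(iu+\zeta\phi(y))-\sinh(iu+\zeta\phi(y))\big]H\big\ra=0.\label{spin}
\end{gather}
In \eqref{spin}, $H$ may also depend on the spins other than $\sigma_y$. If $O$ is a polynomial in $\phi$ depending on
$\alpha$, then at a point of a path where $\la O\ra=0$,
\begin{equation}\label{der0}
\frac{d}{d\alpha}\la O\ra=\big\la\Psi^{-1}\big(\partial_\alpha+\tfrac12\Delta_{\dot C}\big)\Psi O\big\ra .
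\end{equation}
\end{lemma}

\begin{proof}
We have $\hat C^{-1}+(1-\ep^2)\ep^{-2}=(\ep^2\hat J)^{-1}$. Completing the square in each mode, we find that $\la H\ra$ is
proportional to $\sum_\sigma\int H\Psi\,d\mu_C(\phi)$, where $\mu_C$ is the Gaussian law of covariance $C$. The three
formulas are now Gaussian integration by parts, the sum over $\sigma_y$, and the rule for differentiating a
Gaussian integral with respect to its covariance.
\end{proof}

If we sum over $\sigma$ and replace the sum over $y$ by an integral, $\Psi$ becomes a constant times
$\exp(-\int[v(\phi)+iz\phi])$, where
\begin{equation}\label{v}
v(\phi):=\frac{1-\ep^2}{2\ep^2}\phi^2-\frac{\beta}{\zeta^2\ep^2}\Big[\log\frac{\cosh(iu+\zeta\phi)}{\cos u}-i\zeta\phi\tan u\Big]+i\nu\phi .
\end{equation}
The error made in this step is estimated in Appendix \ref{appspin}.

\subsection{Propagators}

For $0\le s\le1$ let $\ell_s:=(s+\ep^2)^{1/2}$ and $D_s:=Je^{-sA}$. Fix $B$ and $n$. For $|\im p|\le B/\ep$, the
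conditions on $j$ give
\[
\operatorname{Re}\hat A(p)\ge1+K^{-1}\min(|\operatorname{Re}p|^2,\ep^{-2})-K|\im p|^2,
\]
as well as $|\hat A|\le K(1+|p|)^2$ and $|\hat A'|\le K\ep^2(1+|p|)^4$. Hence for $|\im p|\le B/\ell_s$
\begin{equation}\label{prop}
|e^{-s\hat A}|\le K\Big(\frac{1+\ep|p|}{1+\ell_s|p|}\Big)^n,\qquad
|\hat D_s|+\frac{\ell_s^2}{\ep^2}|\hat D_s'|\le\frac{K}{(1+\ell_s|p|)^n}.
\end{equation}
In particular, for $s\le t$, the kernel of $e^{-sA}$ is a positive measure which integrates $e^{B|x|/\ell_t}$ to at most $K$.

We put $b:=\frac{d-2}2+\frac1{10}$ and, for a small constant $0<m\le1/4$,
\[
\rho_\ell(x):=\ell^{-d}e^{-|x|/\ell},\qquad W_\ell(x):=(\ell+|x|)^{-2b}e^{-m|x|},\qquad W:=W_\ep .
\]
Since $2b<d$, we have $\rho_\ell*W_{\ell'}\le KW_{\max(\ell,\ell')}$ for $\ell,\ell'\in[\ep,\ell_1]$. A shift of contour in
\eqref{prop} gives $|(\ell_s\partial)^kD_s|\le K\rho_{\ell_s}$. Moreover $C=\int_0^1D_s\,ds+D_1A^{-1}$, and
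$|\hat A|\ge1/2$ for $|\im p|\le2m$. Using also $W\le KJW$ and $A^{-1}=\ep^2+(1-\ep^2)C$, we obtain for each multi-index $k$
\begin{gather}
|(\ep\partial)^kC|\le KW,\qquad e^{-sA}W\le KW,\qquad A^{-1}W\le KW,\label{CW}\\
\|(1+|x|)\partial C\|_1\le K,\qquad\|(\ep\partial)^k\dot C\|_1\le K,\qquad\|(\ep\partial)^kC'\|_1\le K\ep .\label{Cdot}
\end{gather}

\subsection{Counterterms}\label{counter}

We take
\[
u=u_0+\sum_{r\ge2\text{ even},\ r\kappa\le2}u_rg^r,\qquad
\nu=\sum_{r\text{ odd},\ r\kappa\le(d+2)/2}\nu_rg^r,\qquad\cos^2u_0=\frac{\beta}{1-\ep^2},
\]
with $0\le u_0<\pi/2$. At fixed $\ep$, \eqref{v} is then a power series in $g$ without constant term. Let
$V_s=\sum_{r\ge1}g^rV^{(r)}_s$ be the formal solution on $\mathbb R^d$, modulo constants, of Polchinski's equation
\[
\partial_sV_s=\tfrac12\Delta_{D_s}V_s-\tfrac12\nabla V_s\cdot D_s\nabla V_s,\qquad V_0=\int v(\phi).
\]
Its $n$-point kernels, defined for $p_1+\dots+p_n=0$, obey
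\begin{equation}\label{flow}
\begin{split}
\partial_sV^{(r)}_n(p)={}&\frac12\int\frac{dk}{(2\pi)^d}\hat D_s(k)V^{(r)}_{n+2}(p,k,-k)\\
&-\frac12\sum_{r_1+r_2=r}\ \sum_{S\subset\{1,\dots,n\}}V^{(r_1)}_{|S|+1}(p_S,-k_S)\,\hat D_s(k_S)\,V^{(r_2)}_{n-|S|+1}(p_{S^c},k_S),
\end{split}
\end{equation}
where $k_S=\sum_{i\in S}p_i$. They vanish unless $n\le r+2$ and $n-r$ is even, and they lie in $i^n\mathbb R$ at real momenta.

For $\ep\le\frac12\sqrt{1-\beta}$ we fix the coefficients $\nu_r$ and $u_r$, in increasing order of $r$, by
\begin{equation}\label{ren}
V^{(r)}_1=0,\quad\text{respectively}\quad V^{(r)}_2(0,0)=0,\qquad\text{at }s=1 .
\end{equation}
This is possible because at $s=0$ we have $V_1^{(r)}=i\nu_r$, and
\begin{equation}\label{ur}
V^{(r)}_2=-\ep^{-2}\big[2(1-\ep^2)\tan u_0\;u_r+\text{products of lower }u_{r'}\big].
\end{equation}
For larger $\ep$ we interpolate linearly between these coefficients and the value $0$ at $\ep=\sqrt{1-\beta}$. At that end
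point $\theta_R=0$.

\begin{lemma}\label{pert}
Let $\bar\kappa:=\kappa-\frac1{18}$ and $\omega=\omega(r,n):=r\bar\kappa+n\frac{d-2}2-d$. For all $r,n,B$ there are $K,q$ such that, when
$|\im p_i|\le B/\ell_s$,
\begin{equation}\label{Vb}
|V^{(r)}_n(p)|\le K\ell_s^{\omega}(1+\ell_s|p|)^q .
\end{equation}
Along a path, $V^{(r)\prime}_n$ obeys the same bound with an extra factor $(\ep/\ell_s)^{1/4}$. Moreover $u_r$ and $u_r'$ are $O(\ep^{r\bar\kappa})$.
\end{lemma}

\begin{proof}
For $\ep\ge\frac12\sqrt{1-\beta}$ all the $\ell_s$ are of order one, and it suffices to integrate \eqref{flow} from $s=0$.
Otherwise we use the induction of \cite{KKS}, upwards in $r$ and downwards in $n$. By \eqref{prop}, the right hand side of
\eqref{flow} obeys the claimed bounds with $\omega-2$ in place of $\omega$.

The number $\omega_0:=\omega+r/18$ is an integer, and $r\le2\omega_0+7$. Suppose first that $\omega_0\ge1$. Then
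$\omega\ge\omega_0/2\ge1/2$. For $n\ge3$ the coefficient of $\phi^n$ in \eqref{v} is $\ep^{-2}(g\ep^2)^{n-2}$ times an analytic
function of $u$. The bounds on the lower $u_{r'}$ therefore show that the initial value and its derivative are
$O(\ep^\omega)$. The same holds for $n=2$ by \eqref{ur} with $u_r=0$, and for $n=1$ the initial value vanishes. Since
$\omega>1/4$, integration from $0$ to $s$ gives both bounds.

Suppose next that $\omega_0\le0$, so that $\omega<0$. If $n\ge3$ then $(r,n)=(1,3)$, and
\begin{equation}\label{cubic}
V^{(1)}_3=i(1-\ep^2)\sqrt{1-\ep^2/(1-\beta)}
\end{equation}
satisfies the claim. The remaining cases are exactly those of \eqref{ren}. At zero momentum we integrate from $1$ down to $s$.
For $n=2$, the difference $V_2^{(r)}(p,-p)-V^{(r)}_2(0,0)$ vanishes at $s=0$. Its $s$-derivative is even in $p$, hence gains a
factor $\ell_s^2|p|^2$ by Cauchy's formula. It can thus be integrated from $0$, because $\omega+2=r\bar\kappa>1/4$. Finally
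\eqref{ur} gives the bounds on $u_r$.
\end{proof}

By the derivative bound the kernels converge as $\ep\to0$, for $s>0$. By dominated convergence the limits solve the same
integrated equations with $\hat D_s=e^{-s(1+p^2)}$, the single vertex $V_3^{(1)}=i$, and the conditions \eqref{ren}. They are therefore
the \emph{renormalized kernels of the theory \eqref{fisher}} at $z=0$.

\section{The Flow of the Dyson-Schwinger Equations}

Let $B_s$ be an independent Brownian motion of covariance $J$, and
\begin{equation}
X_s:=e^{-sA/2}\phi+\int_0^se^{-(s-t)A/2}dB_t .
\end{equation}
This process has generator $\cL=\frac12\Delta_J-\frac12AX\cdot\nabla$, and the stochastic integral has covariance
$(1-e^{-sA})C$. We fix an order $N\ge10$, restrict the kernels to the momenta of the torus, and define
\begin{gather}
U_s(X):=\sum_{r\le N}g^rV_s^{(r)}(e^{-sA/2}X),\qquad\cE_s:=\partial_sU_s-\cL U_s+\tfrac12\nabla U_s\cdot J\nabla U_s,\\
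\cR_s:=e^{-sA/2}F-\nabla U_s(X_s).
\end{gather}
Up to a constant, $\cE_s$ contains only two kinds of terms: the quadratic terms of \eqref{flow} of order $r>N$, and the difference between
the loop integral in \eqref{flow} and its Riemann sum on the torus. We also use the operators
\[
\nabla^U:=e^{U_s}\nabla e^{-U_s}=\nabla-\nabla U_s,\qquad\cK:=X-C\nabla^U .
\]

\begin{lemma}
For every polynomial $P$ in $X_s$,
\begin{equation}\label{DS}
\la\cK(f)P\ra=-\la\cR_s(Cf)P\ra .
\end{equation}
If $H$ is a polynomial in the fields $X_{t'}$ with $t'\ge t$, and $f_s:=e^{-(t-s)A/2}f$, then
\begin{equation}\label{rec}
\la\cR_t(f)H\ra=\la\cR_0(f_0)H\ra-\int_0^t\big\la\big(\nabla_{f_s}\cE_s+\nabla\nabla_{f_s}U_s\cdot J\cR_s\big)H\big\ra\,ds .
\end{equation}
\end{lemma}

\begin{proof}
To get \eqref{DS}, apply \eqref{DS0} to $e^{-sA/2}f$, integrate the noise by parts, and add the two results.
Next let $H_s$ be the conditional expectation of $H$ given $X_s$, so that $(\partial_s+\cL)H_s=0$. For polynomials $P_s$ in $X_s$,
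\begin{align*}
\frac d{ds}\la P_sH\ra&=\la H(\partial_s+\cL)P_s+\nabla P_s\cdot J\nabla H_s\ra\\
&=\big\la\big[(\partial_s-\cL)P_s+\nabla P_s\cdot J(\nabla U_s+\cR_s)\big]H\big\ra,
\end{align*}
where the second line follows by applying \eqref{DS} to $\la AX\cdot\nabla P_s\,H_s\ra$. For $P_s=\nabla_{f_s}U_s$ the square
bracket is the one which appears in \eqref{rec}. Since $\cR_s(f_s)=F(f_0)-P_s$, the formula follows.
\end{proof}

Let $\mu_{R,M}:=L^{-d}\sum_k\delta_{z_k}$, where the $z_k$ are the zeros of $Z$ in the variable $z$. Let $\theta_c(R)$ be the
smallest positive point in the support of the infinite volume distribution of the zeros in $\theta$. Its mean field value is
$\theta_*:=\arccos\sqrt\beta-\sqrt{\beta(1-\beta)}$. We can now state our result.

\begin{theorem}\label{main}
Let $2\le d\le5$. There are $g_0,m>0$, depending on $d$, $I$ and $\mathcal J$, such that the following holds for $0<g\le g_0$, $\beta\in I$ and
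$j\in\mathcal J$.
\begin{enumerate}
\item For $n\ge2$ and $f_1,\dots,f_n\in C_c^\infty(\mathbb R^d)$, the limit
\[
S_n(f_1,\dots,f_n;z):=\lim_{R\to\infty}\lim_{M\to\infty}\la\Phi(f_1);\dots;\Phi(f_n)\ra
\]
exists locally uniformly for $z$ in the cut plane $\cD:=\mathbb C\setminus(-\infty,-g_0]$. It is Euclidean invariant and
\emph{independent of $\beta$ and $j$}. At $z=0$ it is $O(e^{-m|x|})$ when a non-empty proper subset of the $f_i$ is translated by $x$.

\item At $z=0$ the limit, with the mean inherited from $\phi$, solves the renormalized Dyson-Schwinger equations \eqref{DSlim} of the
theory \eqref{fisher}. For Schwartz test functions with compactly supported Fourier transform, the renormalized Feynman series of
\eqref{fisher} is asymptotic to $S_n$ to all orders as $g\to0$. Moreover $S_3\ne0$.

\item The vague limit $\mu:=\lim_{R\to\infty}\lim_{M\to\infty}\mu_{R,M}$ exists. It is a non-zero measure on $(-\infty,-g_0]$,
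independent of $\beta$ and $j$.

\item We have $\theta_c(R)=\theta_R+O(R^{-4d/(6-d)})$, where $\theta_R$ is determined by the finitely many integrals \eqref{ren}. In particular
\begin{equation}\label{shift}
\theta_c(R)-\theta_*\sim\frac{\sqrt{\beta(1-\beta)}}{R^d}\times
\begin{cases}(4\pi)^{-1}\log R,&d=2,\\ \sum_{n\ge1}j^{*n}(0),&d=3,4,5.\end{cases}
\end{equation}
\end{enumerate}
\end{theorem}

The condition $g\le g_0$ does not restrict the Ising model, since $g$ does not appear in \eqref{Z}. It only places the point
$z=0$ at some distance from the edge. The domain $\cD$ still contains points arbitrarily close to the edge of $\mu$.

The proof needs one more identity, which we derive next.

\subsection{Derivatives along a path}

Let $O$ be a polynomial in $X_\tau$ and, for $s\le\tau$, let $O_s$ be its conditional expectation given $X_s$. Formula
\eqref{der0} leads us to the operator
\[
\cN_s:=e^{U_s}\big(\partial_\alpha+\tfrac12\Delta_{\dot C}\big)e^{-U_s}.
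\]
Its commutator with the multiplication by a polynomial $P$ is
\begin{equation}\label{comm}
[\cN_s,P]=\dot P+\tfrac12\Delta_{\dot C}P+\nabla P\cdot\dot C\nabla^U .
\end{equation}

\begin{lemma}
\begin{equation}\label{Nflow}
\begin{split}
\frac d{ds}\la\cN_sO_s\ra={}&-\la[\cN_s,\cE_s]O_s\ra-\la J\cR_s\cdot[\cN_s,\nabla U_s]O_s\ra\\
&-\tfrac12\la C\cR_s\cdot\dot A(\nabla+\nabla U_s)O_s\ra .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Expanding the last term below, one checks the operator identity
\[
\partial_s+\cL=e^{U_s}\partial_se^{-U_s}+\cE_s-\tfrac12\cK\cdot A(\nabla^U+2\nabla U_s).
\]
The operator $\partial_\alpha+\frac12\Delta_{\dot C}$ commutes with $\partial_s$, $\nabla$ and $X-C\nabla$. Hence $\cN_s$ commutes with
$e^{U_s}\partial_se^{-U_s}$, $\nabla^U$ and $\cK$. Since $(\partial_s+\cL)O_s=0$ for every $\alpha$, the left hand side of \eqref{Nflow} equals
$\la[\partial_s+\cL,\cN_s]O_s\ra$. We insert the identity and remove $\cK$ by \eqref{DS}.
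\end{proof}

\section{Uniform Bounds}

We first bound all moments in terms of the two-point function, and then the remainder $\cR_s$. This returns a better
bound on the two-point function, which closes the argument.

\subsection{Determinant Bound}

We use two published results. The first is the Lee-Yang theorem \cite{LY}: if $J_{xy}\ge0$, then
$\sum_\sigma e^{\sum J_{xy}\sigma_x\sigma_y}\prod_xt_x^{(1+\sigma_x)/2}\ne0$ whenever all $|t_x|<1$. The second is a consequence of the
Helton-Vinnikov theorem \cite{HV}, see \cite[Corollary 6.7]{BB}. A real polynomial in two variables which does not vanish
when $\im s>0$ and $\im t>0$ can be written
\begin{equation}\label{HV}
\pm\det(B+sP+tQ),
\end{equation}
with $B,P,Q$ real symmetric matrices and $P,Q\ge0$.

\begin{lemma}\label{det}
Let $\theta$ be real with $Z\ne0$, and let $G(f,h):=\la\Phi(f);\Phi(h)\ra$. Then $G(f,h)\ge0$ for $f,h\ge0$. If $f_1,\dots,f_n$ are real,
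all $G(|f_i|,|f_k|)\le1$, and $1\le l<n$, then
\begin{equation}\label{cum}
|\la\Phi(f_1);\dots;\Phi(f_n)\ra|\le(8e)^nn!\max_{i\le l<k}G(|f_i|,|f_k|).
\end{equation}
\end{lemma}

\begin{proof}
Give each site its own field $\theta_x$, and replace $e^{i\theta_x\sigma_x}$ by $(1+i\theta_x\sigma_x/q)^q$. We obtain polynomials $Z_q$ which
converge locally uniformly to $Z$ as $q\to\infty$. They are real by spin flip symmetry. By the Lee-Yang theorem they do not vanish
when all $\im\theta_x>0$.

Let $f,h\ge0$. By Hurwitz's theorem, $Z_q(\theta+\zeta\ep^2(sf+th))$ has the form \eqref{HV}, with $B$ invertible for large $q$.
A derivative of order $n$ of its logarithm at the origin is, up to sign, a sum of $(n-1)!$ traces of cyclic products of $n$ blocks
\[
P^{1/2}B^{-1}P^{1/2},\quad Q^{1/2}B^{-1}Q^{1/2},\quad P^{1/2}B^{-1}Q^{1/2},\quad Q^{1/2}B^{-1}P^{1/2}.
\]
The case $n=2$ shows that the squared Hilbert-Schmidt norms of these blocks tend to $G(f,f)$, $G(h,h)$, $G(f,h)$ and $G(f,h)$.
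This proves positivity. If both variables are differentiated, each trace contains at least two mixed blocks. Hence a cumulant
of order $n$ which contains both $\Phi(f)$ and $\Phi(h)$, and no other field, is bounded by
\[
(n-1)!\;G(f,h)\;G(f+h,f+h)^{(n-2)/2}.
\]
Now split each $f_i$ into its positive and negative parts. In each of the groups $i\le l$ and $i>l$ use the polarization formula
$T(f_1,\dots,f_l)=\frac1{l!}\sum_S(-1)^{l-|S|}T(f_S,\dots,f_S)$, where $f_S=\sum_{i\in S}f_i$. The resulting constant is at most
$4^nn^n(n-1)!/(l!(n-l)!)\le(8e)^nn!$.
\end{proof}

\subsection{Moment Bound}

Let $\bar\phi$ be the spatial average of $\la\phi(x)\ra$. Let $K_0$ be a constant with $C\le K_0W$, to be fixed in Section \ref{boot}.
In this subsection and the next one we assume
\begin{equation}\label{hyp}
Z\ne0,\qquad|\bar\phi|\le1,\qquad\la\phi(x);\phi(y)\ra\le2K_0W(x-y).
\end{equation}

Let $\sP:=(n_0^2-\ep^2\partial^2)^{n_0}$, where the integer $n_0$ is large depending on $N$. This operator will absorb
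polynomial factors in the momenta. A \emph{probe} of size $\ell\in[\ep,\ell_1]$ at the point $x$ is one of the variables
\[
X_t(h),\quad X_t(\sP h),\quad X_t(\sP^2h),\quad\Phi(h),\qquad\text{with $h$ real and }|h|\le\ell^b\rho_\ell(\cdot-x).
\]
The first three are \emph{field probes} of time $t\in[0,1]$. Dividing by $\hat\sP$ or $\hat\sP^2$ and shifting contours with
\eqref{prop}, we see that
\begin{equation}\label{ex}
\ell_s^b(e^{-sA/2}X_s)(x),\quad\ell_s^{b+2}(\sP Ae^{-sA/2}\phi)(x),\quad
Y_s(x):=\ell_s^b\big((n_0^2-\ell_s^2\partial^2)^{-d}\sP X_s\big)(x)
\end{equation}
are bounded multiples of probes of size $\ell_s$. So is $\ep^b(\ep\partial)^k\phi(x)$, with size $\ep$, for $|k|\le n_0$.

Fix $\tau\in[0,1]$ and $\lambda\in[\ell_\tau,\ell_1]$. We consider pairs $(O,w)$ of two types.
\begin{itemize}
\item $O=1$ and $w=1$.
\item $O=P-\la P\ra$, where $P$ is a product of a fixed number of field probes of time $\tau$ and size $\lambda$ at a point $y$, and
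$w(x)=\lambda^{2b}W_\lambda(x-y)$.
\end{itemize}
In both cases
\begin{equation}\label{slow}
w(x)\le e^{d|x-x'|/\lambda}w(x').
\end{equation}
If $H$ is a product of probes at $x_1,\dots,x_k$, we write $w(x,H)$ for the maximum of $w$ at $x,x_1,\dots,x_k$. From now on $K$ may depend
on $N$ and on the number of factors of $P$.

\begin{lemma}\label{mom}
Assume \eqref{hyp}. There is a constant $K_*\ge1$ such that, with $M_k:=K_*^kk!$, every product $H$ of $k\ge0$ probes of sizes at most
$\lambda$ satisfies $|\la HO\ra|\le KM_k\,w(x,H)$ for all $x$.
\end{lemma}

\begin{proof}
Averaging \eqref{phi} shows that $\la\sigma_y\ra$ is bounded. By Poisson summation $a^d\sum_yJ(x-y)-1$ and its derivatives are smaller
than any power of $1/R$. Hence $(\ep\partial)^k\la\phi(x)\ra$ is bounded, and so is the mean of every probe.

A centered field probe equals $\Phi(e^{-tA/2}J\sP^kh)$ plus a Gaussian variable independent of the spins. We have
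$|J\sP^kh|\le K\ell^b\rho_\ell(\cdot-x)$ and $\rho_\ell\le KJ\rho_\ell$. Also $\la\phi;\phi\ra=JGJ+\ep^2J$, so that $0\le JGJ\le2K_0W$. At times
$s\le t$ the Gaussian parts have covariance
\[
e^{-(s+t)A/2}\ep^2J+\big(e^{-(t-s)A/2}-e^{-(t+s)A/2}\big)C .
\]
Consider two probes of sizes $\ell\le\ell'$ at $x$ and $x'$, with spin parts $\Phi(f)$ and $\Phi(f')$. By \eqref{CW}, both $G(|f|,|f'|)$
and their Gaussian covariance are bounded by $K\ell'^{2b}W_{\ell'}(x-x')\le K$.

By Lemma \ref{det} a cumulant of $n$ probes is therefore at most $K^nn!$. It gains a factor $w(x,H)$ if it contains probes of both
$H$ and $P$. We expand $\la HO\ra$ into cumulants. For $O=P-\la P\ra$ every term contains such a mixed cumulant. We conclude with
$\sum_\pi\prod_{B\in\pi}|B|!\le2^nn!$, where $\pi$ runs over the partitions of $n$ objects.
\end{proof}

Any $n$ points can be split into two groups whose distance is at least $1/n$ times their diameter. The same proof thus gives,
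for probes $Y_1,\dots,Y_n$ of size $\ell_1$,
\begin{equation}\label{clus}
|\la Y_1;\dots;Y_n\ra|\le K^nn!\,e^{-m\operatorname{diam}(x_1,\dots,x_n)/n}.
\end{equation}

\subsection{Remainder Bound}

A \emph{local polynomial} $\cP_x$ of scale $s$ is a sum over $0\le n\le2N+2$ of integrals of $Y_s(y_1)\cdots Y_s(y_n)$ against complex measures
$\pi_n$ such that $\int e^{d\sum|y_i-x|/\ell_s}\,d|\pi_n|\le K$. We put $\gamma_s:=(g+1/L)\ell_s^{1/3}$.

\begin{lemma}\label{loc}
With local polynomials which differ from one formula to the next,
\begin{equation}\label{Uloc}
U_s=\gamma_s\ell_s^{-2b-2}\int\cP_x\,dx,\qquad\nabla U_s(x)=\gamma_s\ell_s^{-b-2}\cP_x .
\end{equation}
The same formulas hold for $\dot U_s$. They hold for $U_s'$ with an extra factor $(\ep/\ell_s)^{1/4}$, and for $\cE_s$ and $\dot\cE_s$, modulo
constants, with an extra factor $\gamma_s^N\ell_s^{-2}$. Applying $\dot A$ to $\nabla U_s$ costs at most a factor $\ell_s^{-4}$.
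\end{lemma}

\begin{proof}
Express $X_s$ in terms of $Y_s$. Each leg then carries the factor
\[
\ell_s^{-b}\,e^{-s\hat A(p)/2}\,(n_0^2+\ell_s^2p^2)^d/\hat\sP(p),
\]
which is $O(\ell_s^{-b}(1+\ell_s|p|)^{2d-2n_0})$ by \eqref{prop}. For large $n_0$ this beats the polynomial growth in \eqref{Vb}. Shifting each
independent momentum by $2d/\ell_s$ gives the required decay in position space. The powers of $\ell_s$ follow from
$\omega(r,n)-nb\ge r/3-2b-2$, which holds because $n\le r+2$.

On kernels, the dot differs from the prime by a linear vector field in $p$ and a constant. By Cauchy's formula this only increases $q$.
The symbol of $\dot A$ is $O((1+|p|)^4)$. The terms of $\cE_s$ of order $r>N$ are bounded like the right hand side of \eqref{flow}. In the
other terms Poisson summation gains a factor $e^{-L/\ell_s}\le K\gamma_s^N$. Finally $\dot\cE_s$ has the same form as $\cE_s$, with one factor dotted.
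\end{proof}

We define
\[
\cQ_s:=\sP J\cR_s,\qquad\vartheta_s:=|z|+\gamma_s^{N+1}\ell_s^{-b-2}.
\]
Since $(N+1)/3>b+2$, the power of $\ell_s$ in $\vartheta_s$ is positive.

\begin{lemma}\label{rem}
Assume \eqref{hyp}. There are $K$ and $q$ with the following property. If $s\le\tau$, and $H$ is a product of $k$ field probes with times
at least $s$ and sizes in $[\ell_s,\lambda]$, then
\begin{equation}\label{remb}
|\la\cQ_s(x)HO\ra|\le K\,\vartheta_s\,(k+1)^qM_k\,w(x,H).
\end{equation}
\end{lemma}

\begin{proof}
We start with a crude bound. The part of $\cQ_s(x)$ which contains $F$ is $F(Cf)$, with $f=\sP Ae^{-sA/2}\delta_x$. By \eqref{DS0}, applied at fixed
noise, it can be replaced by $\nabla_{Cf}-\phi(f)$, the derivative being taken in $\phi$. By \eqref{ex}, $\phi(f)$ is $K\ell_s^{-b-2}$ times a probe.
The derivative turns a probe of $H$ into a number bounded by $K\ell_s^{b-d}\le K\ell_s^{-b-2}$. It turns a probe of $P$ into a number
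bounded by $K\ell_s^{-b-2}w(x)$. Since $\nabla U_s$ has degree at most $N+1$, Lemmas \ref{mom} and \ref{loc} give
\begin{equation}\label{crude}
|\la\cQ_s(x)HO\ra|\le K\ell_s^{-b-2}(k+1)^{N+1}M_k\,w(x,H).
\end{equation}

Let $q:=\max(q_0,(N+1)^2)$, with $q_0$ from Lemma \ref{bare}. Let $\mathcal A$ be the best constant in \eqref{remb}, over all $s$, $x$, $k$ and $H$,
the parameters of the model being fixed. It is finite by \eqref{crude}, because $\vartheta_s\ge\vartheta_0>0$.

We now apply \eqref{rec} with $f=\sP J\delta_x$, and with $HO$ in place of $H$. The function $f_s$ integrates $e^{d|y-x|/\ell_t}$ to at most $K$. By
\eqref{slow}, all spatial integrals thus reproduce $w(x,H)$ up to a constant. There are three terms.
\begin{itemize}
\item The term at time $0$ is bounded by Lemma \ref{bare}, provided $k\gamma_0\le1$.
\item The term $\nabla\cE_s$ has degree at most $2N+1$ and is bounded by Lemma \ref{mom}. Its time integral is
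$\int_0^t\gamma_s^{N+1}\ell_s^{-b-4}ds\le K\vartheta_t$.
\item In the last term one factor $Y_s$ of $\nabla U_s$ is replaced by $\ell_s^b(n_0^2-\ell_s^2\partial^2)^{-d}\cQ_s$. At most $N$ new probes, of time $s$ and
size $\ell_s$, are added to $H$. We can use the definition of $\mathcal A$, and $\int_0^t\gamma_s\ell_s^{-2}ds\le K\gamma_t$.
\end{itemize}
Therefore, for $k\gamma_0\le1$ and with a constant $K_2\ge1$,
\[
\frac{|\la\cQ_t(x)HO\ra|}{\vartheta_t(k+1)^qM_kw(x,H)}\le K+K_2\,\gamma_t(k+1)^N\mathcal A .
\]
If $K_2\gamma_t(k+1)^N\le1/2$, this applies and the ratio is at most $K+\mathcal A/2$. Otherwise $\gamma_t^{-1}\le2K_2(k+1)^N$, and \eqref{crude} bounds the
same ratio by $K\gamma_t^{-N-1}(k+1)^{N+1-q}\le K$. Hence $\mathcal A\le K+\mathcal A/2$.
\end{proof}

\subsection{Two-point Function Bound}\label{boot}

\begin{lemma}\label{two}
There is $g_0>0$ such that \eqref{hyp} holds for $g\le g_0$, $|z|\le g_0$, $L\ge1/g_0$ and $R$ large. Moreover $Z\ne0$ for
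$|\theta|\le\theta_R+\zeta\ep^2g_0$.
\end{lemma}

\begin{proof}
We take $N=10$, and show first that \eqref{hyp} improves itself. Let $\Sigma(x,y):=\la(JF)(x);\phi(y)\ra$. By \eqref{DS0} the symmetric kernel
$\Gamma:=C-\la\phi;\phi\ra$ satisfies $A\Gamma=\Sigma$. Differentiating $e^{-sA}\Gamma e^{-sA}$ we get
\begin{equation}\label{Gam}
\Gamma=\int_0^1e^{-sA}(\Sigma+\Sigma^T)e^{-sA}ds+A^{-1}e^{-A}\Sigma e^{-A}.
\end{equation}
We have $Je^{-sA/2}F=J\nabla U_s+\sP^{-1}\cQ_s$. Apply Lemmas \ref{mom}--\ref{rem} with $\tau=s$, $\lambda=\ell_s$, and for $P$ the first probe of
\eqref{ex}. This gives
\[
|(e^{-sA/2}\Sigma e^{-sA})(x,y)|=|\la(Je^{-sA/2}F)(x);(e^{-sA/2}X_s)(y)\ra|\le Kg_0\,\ell_s^{-5/3}W(x-y).
\]
The factor $\ell_s^{-5/3}\le s^{-5/6}$ is integrable, so \eqref{Gam} and \eqref{CW} yield $|\Gamma|\le Kg_0W$. Similarly, by \eqref{DS0}, $\bar\phi$ is the spatial
average of $-e^{1/2}\la Je^{-A/2}F\ra$. The same lemmas with $O=1$ and $s=1$ give $|\bar\phi|\le Kg_0$. The constants do not depend on $g_0$. For $g_0$
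small we conclude that
\begin{equation}\label{better}
|\bar\phi|\le\tfrac12,\qquad\la\phi(x);\phi(y)\ra\le\tfrac32K_0W(x-y).
\end{equation}

Now fix $R$, $M$, $\beta$, $j$ and follow a curve of parameters. First, at $z=0$, we decrease $\ep$ from $\sqrt{1-\beta}$ to its final value. By
\eqref{units}, $g$ and $1/L$ stay below their final values. Then we move $z$ within $[-g_0,g_0]$.

At the starting point $\theta=u=0$ and $\bar\phi=0$. The random walk bound \cite{Fi2} states that $0\le\la\sigma_x\sigma_y\ra\le\sum_{n\ge0}(\beta a^dJ)^n(x,y)$, with
matrix powers. Since $\beta<1$, it implies \eqref{hyp} if $m$ is small and $K_0$ is large. This fixes $m$ and $K_0$.

The part of the curve where \eqref{hyp} holds is open by \eqref{better}. It is also closed. Indeed Lemma \ref{mom} bounds all spin
correlations on it. If $Z$ tended to zero, all unnormalized correlations would then vanish at the limit point, and so would every
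Boltzmann weight, which is absurd. Hence \eqref{hyp} holds on the whole curve. Along it $\theta$ moves continuously from $0$ to
$\theta_R+\zeta\ep^2g_0$, and $Z$ is even in $\theta$.
\end{proof}

From now on \eqref{hyp} is established. For every $N$, the previous lemmas hold as soon as $R$ is large enough.

\subsection{Complex Field Bound}\label{complex}

Since $Z$ is a real trigonometric polynomial with real zeros,
\begin{equation}\label{chi}
\chi(z):=-L^{-d}\partial_z^2\log Z=\int\frac{d\mu_{R,M}(t)}{(z-t)^2},\qquad\chi(0)=L^{-d}G(1,1)\le K .
\end{equation}
By Lemma \ref{two} there is no zero in $[-g_0,\theta_R/\zeta\ep^2]$. The right end of this interval tends to infinity, because $\theta_R\to\theta_*>0$
(see Appendix \ref{apppert}).

\begin{lemma}\label{cplx}
For $n\ge2$, $z$ in a compact subset of $\cD$ and $R$ large,
\[
|\la\Phi(f_1);\dots;\Phi(f_n)\ra|\le K\,a^d\sum_x|f_1(x)|\prod_{i\ge2}\|f_i\|_\infty .
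\]
At fixed $R$, all spin correlations converge there as $M\to\infty$.
\end{lemma}

\begin{proof}
Let $z$ depend on the site, and put $\psi_x:=-a^{-d}\partial_{z_x}\log Z$. When all $\im z_y>0$ we have $\im\psi_x\ge0$, since this holds for the
polynomials $Z_q$. For constant $z$ in our compact set all zeros $t$ satisfy $|t|\le K|z-t|$. Hence \eqref{chi} gives
\[
\im\psi_x=\im z\int|z-t|^{-2}d\mu_{R,M}(t)\le K\im z .
\]
By the Borel-Carath\'eodory inequality, $|\psi_x(z+f)-\psi_x(z)|\le K\im z$ for complex $f$ with $\|f\|_\infty\le\frac12\im z$. Cauchy's formula now gives the
claim with an extra factor $|\im z|^{2-n}$, and the lower half plane follows by conjugation. Near a real point $z_0>-g_0$ the cumulant is
analytic. We remove the extra factor by multiplying by $((z-z_0)^2-r^2)^n$ and using the maximum principle in $|z-z_0|\le r$.

At fixed $R$ the same argument bounds the correlations, uniformly in $M$, on compact subsets of the connected domain formed by
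$\im\theta\ne0$ and the interior of the interval of Lemma \ref{two}. For imaginary $\theta$ the weight is positive and Dobrushin's uniqueness
condition holds, because $\beta a^d\sum_xJ(x)<1$ \cite[Chapter 6]{FV}. So the correlations converge for such $\theta$, and Vitali's theorem concludes.
\end{proof}

By dominated convergence, \eqref{DS} and the bounds of Lemmas \ref{mom} and \ref{rem} remain valid at $M=\infty$.

\subsection{The limit $R\to\infty$}

\begin{lemma}\label{path}
Let $z=0$, $M=\infty$ and $H(\phi)=\prod_i\phi(f_i)$, with real $f_i\in C_c^\infty$. There is $c>0$ such that $\la H(\phi)\ra$ varies by $O(\ep^c)$ along any path.
\end{lemma}

\begin{proof}
Let $\ep\le\tau\le1$. As $\la\cL H(X_s)\ra$ is bounded, $\la H(X_\tau)\ra=\la H(\phi)\ra+O(\tau)$. We first work at finite $M$. At a given point of
the path, let $O$ be $H(X_\tau)$ minus its mean at that point. We take $\lambda=\ell_1$, so that $w(x)\le e^{-m|x|}$. For large $N$, Lemma \ref{bare} gives
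\[
\frac d{d\alpha}\la H(X_\tau)\ra=\la\cN_0O_0\ra+O(\ep).
\]

We bound \eqref{Nflow} using \eqref{comm}, $J\cR_s=\sP^{-1}\cQ_s$ and $C\cR_s=A^{-1}\sP^{-1}\cQ_s$. Constants multiplied by $O$ have zero mean and can be dropped.
Every other term contains one factor $\cQ_s$, $\cE_s$ or $\dot\cE_s$, which yields $\ell_s^{(N+1)/3}$ times a fixed power of $\ell_s$. It contains at most two
further local polynomials, and these factors are linked by kernels of bounded $L^1$ norm, by \eqref{Cdot}. A contraction of two fields
$Y_s$ by $\Delta_{\dot C}$ costs at most $K\ell_s^{-d}$.

One integral over the torus remains. In the terms which contain $O_s$, the Markov property allows us to replace $O_s$ by $O$, and
this integral is controlled by $w$. In the terms which contain $\nabla O_s$ it is controlled by $e^{-(\tau-s)A/2}f_i$, and we use
Lemmas \ref{mom} and \ref{rem} with the pair $(1,1)$. Thus \eqref{Nflow} is $O(\ell_s^{(N+1)/3-K_1})$, where $K_1$ \emph{depends only on $d$}. Taking $N$ large, we get
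\begin{equation}\label{step}
\frac d{d\alpha}\la H(X_\tau)\ra=\la\cN_\tau O\ra+O(\tau).
\end{equation}

We integrate over $\alpha$ and let $M\to\infty$ by dominated convergence. In infinite volume we can return to fixed coordinates. With
$T:=-\Omega x\cdot\partial$, we have $\dot P=P'+TX\cdot\nabla P$ for polynomials, and $\dot C=C'-TC-(TC)^T$. Since $O'=0$,
\[
\cN_\tau O=-U_\tau'O+\tfrac12\nabla^U\cdot C'\nabla^UO+T\cK\cdot\nabla^UO .
\]
In expectation all spatial integrals converge absolutely, since $w$ decays exponentially. By Lemma \ref{loc} and \eqref{Cdot} the first
two terms contribute $O(\ep^{1/4}\tau^{-K_1})$. By \eqref{DS} the last one contributes $-\la TC\cR_\tau\cdot\nabla^UO\ra$. This is $O(\tau)$ for large $N$, by
Lemma \ref{rem} and the bound on $\partial C$ in \eqref{Cdot}. The total variation is thus $O(\tau+\ep^{1/4}\tau^{-K_1})$. We choose $\tau$ of order $\ep^c$, with
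$c=1/(4K_1+4)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let first $z=0$. Summing Lemma \ref{path} over dyadic intervals of $\ep$, we see that the moments of $\phi$ converge as $R\to\infty$. Paths at
fixed $\ep$ show that the limits depend neither on $\beta$, nor on $j$, nor on the orientation of the lattice. They are therefore $O(d)$
invariant. Translation invariance follows from lattice invariance and Lemma \ref{mom}. For $n\ge2$ the cumulants of the $\phi(f_i)$ and of the
$\Phi(f_i)$ differ by $O(\ep^2)$. The exponential decay follows from \eqref{cum}, as in the proof of Lemma \ref{mom}.

A derivative in $z$ inserts $-i\Phi(1)$ into a cumulant. Let $(e_k)_{k\in\mathbb Z^d}$ be a smooth partition of unity by translates of a compactly supported function. By
\eqref{clus} and dominated convergence, every Taylor coefficient at $z=0$ has a universal and Euclidean invariant limit. Lemma \ref{cplx}
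and Vitali's theorem then give part 1. They also give the convergence of $\chi$ on $\cD$ to $\chi_\infty(z)=S_2(e_0,1;z)$. Part 2 is proved in
Appendix \ref{apppert}, together with $\chi_\infty'(0)\ne0$.

By \eqref{chi} the measures $t^{-2}d\mu_{R,M}(t)$ have bounded mass. The formula
\[
\partial_z\chi(z)=-2\int(z-t)^{-3}d\mu_{R,M}(t)
\]
therefore passes to vague limits, and it determines the measure. Both limits in part 3 thus exist, and $\mu$ is universal. It is carried by
$(-\infty,-g_0]$ by Lemma \ref{two}, and it is non-zero because $\chi_\infty$ is not constant.

Finally write $\theta_c(R)=\theta_R-\zeta\ep^2z_R$. Lemma \ref{two} gives $z_R\le-g_0$, and vague convergence gives
$\liminf z_R\ge\max\operatorname{supp}\mu>-\infty$. Since $\zeta\ep^2$ is of order $R^{-4d/(6-d)}$, the first claim of part 4 follows. Formula \eqref{shift} is
computed in Appendix \ref{apppert}.
\end{proof}

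\section{Discussion and Conclusion}

Theorem \ref{main} describes the crossover region between mean field behavior and the edge. The proof never estimates the absolute
value of the Gibbs weight. The Lee-Yang theorem provides bounds of order one at every scale, and the flow equation improves them into
small bounds at short distances.

Several questions remain open. We have not determined the behavior of $\mu$ at the end of its support, where Fisher's exponent should
appear. We have shown that $z_R$ is bounded, but not that it converges to this end point. That would require excluding zeros
of vanishing density beyond the support of $\mu$. We have not proved that the Feynman series is Borel summable. It would also be
interesting to treat repulsive gases at negative activity, for which a substitute for Lemma \ref{det} is needed.

\appendix

\section{Elimination of the spins}\label{appspin}

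This appendix justifies the replacement of $\Psi$ by $e^{-U_0-iz\int\phi}$. It uses Lemmas \ref{pert} and \ref{mom}, but not Lemma \ref{rem}.

\begin{lemma}\label{bare}
Assume \eqref{hyp}. There is $q_0$ such that, if $H$ is a product of $k\le1/\gamma_0$ field probes of sizes at most $\lambda$,
\[
|\la\cQ_0(x)HO\ra|\le K\vartheta_0(k+1)^{q_0}M_k\,w(x,H).
\]
In the setting of Lemma \ref{path} at finite $M$, and for $N$ large, $\frac d{d\alpha}\la O_0\ra=\la\cN_0O_0\ra+O(\ep)$.
\end{lemma}

\begin{proof}
By \eqref{units}, the numbers $\ep^{-1}$, $a^{-1}$, $\zeta^{-1}$ and $\vartheta_0^{-1}$ are bounded by powers of $R$. We call an error \emph{negligible} if it carries an
arbitrarily high power of $1/R$ once an integer $n$ is large enough. We choose $n$ depending on $N$, and then $n_0\ge n$. Put
\[
\delta:=\zeta\ep^{-b}=c_\beta g\ep^{\kappa-1/10}\le K\min(\gamma_0,R^{-d/4}).
\]
The variable $t:=\zeta\phi(y)$ is $K\delta$ times a probe. The spin $\sigma_y$ is a bounded constant plus at most $KR^d$ times a probe. We make three replacements.

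First we remove the spins. Let $T(t)$ and $S(t)$ be the Taylor polynomials of degree $n-1$ of $\tanh(iu+t)$ and $1/\cosh(iu+t)$. Then
\[
\sigma_y-T=S\,(\sigma_y\cosh-\sinh)+\sigma_y(1-S\cosh)+(S\sinh-T).
\]
The first term does not contribute, by \eqref{spin}. The last two parentheses are entire functions of $t$. They vanish to order $n$, and their
Taylor coefficients are at most $K2^l/l!$. By Lemma \ref{mom}, even in the presence of a second spin, replacing $\sigma_y$ by $T$ costs at most $w(y,H)$ times
\[
KR^{2d}\sum_{l\ge n}\frac{(K\delta)^l}{l!}M_{k+l+2}\le KR^{2d}\,\delta^n(k+1)^{n+2}M_k\,(1-K\delta)^{-k-n-3}.
\]
The last factor is bounded, since $\delta$ is small and $k\delta\le K$. This error is negligible.

Next we replace $a^d\sum_y$ by an integral. By Poisson summation the error is at most $Ka^n$ times the $L^1$ norm of the derivatives of order $n$
of the summand. The kernels $\sP J$ and $\dot C$ are smooth at scale $\ep$, and $\ep^b(\ep\partial)^l\phi(y)$ is a bounded multiple of a probe for $|l|\le n$. We thus gain
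$(a/\ep)^n=R^{-n}$, and this error is negligible too.

We are left with a Taylor polynomial in $\phi$ of \eqref{v}, which we finally truncate at order $g^N$. By the bounds on the initial values in Lemma
\ref{pert} and the power counting of Lemma \ref{loc}, the omitted part of $dv/d\phi$ is $K\gamma_0^{N+1}\ep^{-b-2}$ times products of at most $n$ probes.
The term $iz$ of $F$ contributes $K|z|$. This proves the first claim, with $q_0=n+2$.

For the second claim we start from \eqref{der0}, whose integrand has degree at most two in the spins. Two distinct spins are replaced one
after the other. For coinciding spins we use $\sigma_y^2=1=T^2+dT/dt+O(t^{n-1})$, the last term being a polynomial. Up to a negligible error the result is \eqref{der0},
with each factor $e^{\sigma_y(iu+t)}$ of $\Psi$ replaced by the exponential of a Taylor polynomial of $\log\cosh(iu+t)$. The other two replacements commute
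with $\partial_\alpha$, because $g$ is fixed and the sites do not move in lattice coordinates. We arrive at $\la\cN_0O_0\ra$. As $O$ is centered, each error
carries either a factor $w$ or a test function, hence is summable over the torus. The largest error comes from the truncation. It is
$O(\ep^{(N+1)/3-K_1})$, with $K_1$ depending only on $d$.
\end{proof}

\section{Comparison with Perturbation Theory}\label{apppert}

\subsection{The Dyson-Schwinger equations of the limit}

Let $z=0$, $A_0:=1-\partial^2$ and $C_0:=A_0^{-1}$. Let $U^0_s$ be the limit of $U_s$, built from the renormalized kernels of \eqref{fisher} up to order $N$. In the
limit $R\to\infty$ we have $X_s=e^{-sA_0/2}\phi+\eta_s$, where $\eta_s$ is an independent Gaussian field of covariance $(1-e^{-sA_0})C_0$.

The bounds of Lemma \ref{mom} are uniform. By a partition of unity and approximation, the convergence of moments therefore extends to
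Schwartz test functions and, for fixed $s>0$, to the fields $Y_s$. The kernels of Lemma \ref{loc} converge by dominated convergence. Hence \eqref{DS} and
Lemma \ref{rem} give in the limit
\begin{equation}\label{DSlim}
\la X_s(f)H\ra=\la\nabla_{C_0f}H\ra-\la H\,\nabla_{C_0f}U^0_s\ra+O\big(g^{N+1}s^{(N+1)/6-b/2-1}\big),
\end{equation}
for every $N\ge10$, every Schwartz function $f$ and every product $H$ of fields $X_s(f_i)$. The remainder vanishes as $s\to0$. So \eqref{DSlim} becomes an exact
equation of motion at fixed $g$, in which $\nabla U_s^0$ defines the renormalized product $\frac{ig}2\phi^2$.

\subsection{The Feynman series}

Take $s=1$. Then \eqref{DSlim} holds for products of probes of size one, uniformly in their positions, and $\nabla U_1^0$ is an integral of such
products. We iterate the equation. Each step either removes two fields or gains a power of $g$. After finitely many steps each moment of $X_1$
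is thus written as a polynomial in $g$ plus $O(g^{N+1})$.

The formal measure $e^{-U^0_1}d\mu_{C_0}$ satisfies the same recursion without remainder, so this polynomial is its Feynman expansion. By Polchinski's
equation that measure is, up to order $N$, the law of $e^{-A_0/2}\phi+\eta_1$ in the renormalized theory \eqref{fisher}. We subtract the
cumulants of $\eta_1$ on both sides. This gives the asymptotic expansion of $S_n$ for all test functions $e^{-A_0/2}f$ with $f$ a Schwartz function. These
include the test functions of Theorem \ref{main}.

At first order, by \eqref{cubic}, and with $h_k:=C_0e^{-A_0/2}e_k$,
\[
\la X_1(e_0);X_1(e_k);X_1(e_l)\ra=-ig\int h_0h_kh_l+O(g^2),
\]
uniformly in $k$ and $l$. We use this formula for $|k|+|l|\le K\log(1/g)$, and \eqref{clus} otherwise. Summing over $k$ and $l$ gives
\[
\chi_\infty'(0)=-iS_3(e_0,1,1;0)=-g+O\big(g^2\log^{2d}(1/g)\big).
\]
This is non-zero for $0<g\le g_0$, after decreasing $g_0$ if necessary. In particular $S_3\ne0$.

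\subsection{The shift of the edge}

The function $u-\beta\tan u$ is stationary at $u_*=\arccos\sqrt\beta$, where it equals $\theta_*$. By Lemma \ref{pert},
$u-u_*=O(\ep^2+\ep^{2\bar\kappa})$ and $\zeta\ep^2\nu_r=O(\ep^{\kappa+3\bar\kappa})$ for $r\ge3$. Recall that $R^{-d}$ is of order $\ep^{2\kappa}$. Hence \eqref{theta} gives
\[
\theta_R=\theta_*-\zeta\ep^2g\nu_1+O(\ep^4)+o(R^{-d}).
\]
By \eqref{flow}, \eqref{ren} and \eqref{cubic}, $\nu_1=-\frac12(1+O(\ep^2))(C(0)+O(1))$. Moreover
\[
C(0)=\ep^{2-d}\sum_{n\ge1}(1-\ep^2)^{n-1}j^{*n}(0),\qquad\tfrac12\zeta g\ep^{4-d}=\sqrt{\beta(1-\beta)}\,R^{-d}.
\]
For $d\ge3$ the sum tends to $\sum_{n\ge1}j^{*n}(0)<\infty$, and $\ep^4=o(R^{-d})$. For $d=2$ we have $j^{*n}(0)\sim(4\pi n)^{-1}$, while $\ep^{-2}$ is of order $R$.
This proves \eqref{shift}.

\end{document}
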